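\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ort}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\II}{I\!I}
\newcommand{\wtop}{{\wedge^{\mathrm{top}}}}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
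\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\begin{center}
{\Large\bf The rational cohomology of the moduli space of Einstein metrics on the K3 manifold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{8mm}
\begin{center}
\begin{minipage}{.8\textwidth}
\noindent{\small Using Arthur's endoscopic classification, we prove that the moduli space of Einstein metrics on the K3 manifold and the orthogonal group of the K3 lattice both have Poincar\'e polynomial $1+t^4+t^8+\dots+t^{36}+t^{35}+5t^{38}$.}
\end{minipage}
\end{center}
\vspace*{8mm}

\section{Introduction}

Let $Z$ be the smooth $4$-manifold underlying a K3 surface. Its intersection form is the even unimodular lattice $\II_{3,19}$. We write $\Gamma$ for the orthogonal group of this lattice and $\cD$ for the $57$-dimensional space of positive $3$-planes in $\II_{3,19}\otimes\R$. Every Einstein metric on $Z$ is hyperk\"ahler, and its self-dual harmonic $2$-forms define a point of $\cD$. This identifies the moduli space of Einstein metrics of volume $1$ with
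\[ \cM=\Gamma\backslash\cD^\circ, \]
where $\cD^\circ$ consists of the planes orthogonal to no lattice vector of square $-2$ \cite[Section 12.K]{Besse}. The other points of $\Gamma\backslash\cD$ correspond to orbifold metrics. By theorems of Freedman and Quinn, $\Gamma$ is also the topological mapping class group of $Z$ \cite{Quinn}. The tautological $3$-plane bundle has a first Pontryagin class $\kappa\in H^4(\Gamma,\Q)$.

Degen \cite{Degen} proved that $\Gamma\backslash\cD$ is simply connected and asked about the higher Betti numbers of $\Gamma$. Giansiracusa, Kupers and Tshishiku \cite{GKT} showed that $\kappa^i\neq0$ for $i\leq8$, using results of van der Geer--Katsura and Petersen on polarized K3 surfaces. We determine the cohomology completely.

\begin{thm}\label{thm:main}
The natural map $H^*(\Gamma,\Q)\to H^*(\cM,\Q)$ is an isomorphism, and
\[ \sum_i\dim H^i(\cM,\Q)\,t^i=(1+t^4+t^8+\dots+t^{36})+t^{35}+5t^{38}. \]
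The cohomology in degrees divisible by $4$ is $\Q[\kappa]/(\kappa^{10})$.
\end{thm}

\begin{rem}
This also determines the ring structure: for degree reasons, the classes of degree $35$ and $38$ have product zero with every class of positive degree. All six are Eisenstein classes. The one in degree $35$ comes from the elliptic cusp form of weight $20$ and the non-constant Hecke eigenfunction on the two definite even unimodular lattices of rank $16$.
\end{rem}

By a theorem of Franke, $H^*(\Gamma,\C)$ is assembled from the square-integrable automorphic forms on the groups $\Ort(\II_{r,r+16})$ with $r\leq3$. The classification of Chenevier and Lannes \cite{CL} leaves few Arthur parameters for these forms. For odd $r$ the multiplicity formula of \cite{Taibi} does not apply. We therefore use poles of standard $L$-functions to lift cusp forms to symplectic groups, and find that there are none for $r\geq1$. It remains to determine the residues of Eisenstein series and the differentials of Franke's spectral sequence. Sections \ref{sec:Franke}, \ref{sec:VZ} and \ref{sec:Arthur} provide the background. Cusp forms are treated in Section \ref{sec:Theta} and residues in Section \ref{sec:Residues}, and Section \ref{sec:Proof} completes the proof.

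\begin{rem}
We use Arthur's classification \cite{Arthur}, which was stated subject to several results not available at the time. These have since been supplied by M\oe glin and Waldspurger, by \cite{AGIKMS} and, in the case of the weighted fundamental lemma, by the recent preprint \cite{HD}. Theorem \ref{thm:main} depends on these works.
\end{rem}

\section{Automorphic forms and cohomology}\label{sec:Franke}

For $0\leq r\leq3$ let $\Gamma_r=\Ort(\II_{r,r+16})$, where $\II_{0,16}=E_8(-1)^2$. Let $G_r=\Ort(r,r+16)$, with maximal compact subgroup $K=\Ort(r)\times\Ort(r+16)$ and complexified Lie algebra $\fg=\fk+\fp$. We write $H^*(W)$ for the $(\fg,K)$-cohomology of a module $W$.

By an automorphic form on $G_r$ we mean an adelic automorphic form of level one. For $r\geq1$ this is a function on $\Gamma_r\backslash G_r$. Since $\Gamma_r$ contains reflections, restriction identifies these forms with the forms of level one on the special orthogonal group, compatibly with constant terms and Eisenstein series. So the theory for connected groups applies, but we must keep track of the action of all of $K$.

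For a partition $\lambda$ with at most $N/2$ parts, let $V_\lambda$ be the irreducible representation of $\Ort(N)$ on traceless tensors of type $\lambda$, and put $\wedge^k=V_{(1^k)}$. We have $V_\lambda\cong V_\lambda\otimes\det$ exactly when $\lambda$ has $N/2$ parts. An infinitesimal character of $G_r$ is \emph{small} if the absolute values of its coordinates form a set $S$ of $8+r$ distinct integers in $[0,10]$. We use the same word for forms and representations with such a generalized infinitesimal character.

Let $P$ be a parabolic subgroup with Levi factor $M=\GL_{h_1}\times\dots\times\GL_{h_m}\times G_{r-h}$, where $h=\sum h_i$. Its Lie algebra has a Langlands decomposition $\fm+\fa+\fn$, and we put $K_M=K\cap M$ and $\fp_M=\fp\cap\fm$. For representations $\rho_i$ of $\GL_{h_i}$ and $\sigma$ of $G_{r-h}$ let
\[ \cI(\rho_1,\dots,\rho_m;\sigma)=\operatorname{Ind}_P^{G_r}\bigl(\rho_1\boxtimes\dots\boxtimes\rho_m\boxtimes\sigma\otimes\C[\fa]\bigr). \]
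Here induction is normalized and $\C[\fa]$ is the space of polynomials in the functions $\log|\det_i|$. When $m=1$ we write $\rho\rtimes\sigma$ for the induced representation without logarithms. In such lists an integer $x$ stands for the character $|\cdot|^x$ of $\GL_1$.

A form is \emph{tempered} if the real parts of its cuspidal exponents lie in the closed cone spanned by the negative roots. Let $\cA_\varphi$ be the space of forms with cuspidal support $\varphi$, and $\cA^t_\varphi$ the subspace of tempered ones.

\begin{thm}[{\cite[Theorems 13, 14 and 18]{Franke}, \cite{FS}; see also \cite{Waldspurger}}]\label{thm:Franke}\leavevmode
\begin{enumerate}[(i)]
\item For $r\geq1$ and algebraic $F$ we have $H^*(\Gamma_r,F)=\bigoplus_\varphi H^*(\cA_\varphi\otimes F)$. The space $\cA_\varphi$ is spanned by the Laurent coefficients of the Eisenstein series of $\varphi$ at the point of the closed positive chamber determined by $\varphi$. The same holds for $\GL_n$.
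\item $\cA^t_\varphi$ is spanned by square-integrable forms and by Taylor coefficients, at unitary points, of Eisenstein series induced from square-integrable forms.
\item $\cA_\varphi$ has a finite increasing filtration whose associated graded module is the direct sum of the \emph{pieces} $\cI(\rho_1,\dots,\rho_m;\cA^t_{\varphi'})$, $m\geq0$, of total cuspidal support $\varphi$. Here $\rho_i$ is the space of tempered forms of a given support on $\GL_{h_i}$, twisted by $|\det|^{s_i}$, and $s_1>\dots>s_m>0$. The pieces are ordered by the Euclidean length of their exponents. The projection to a piece is the part of the constant term along $P$ with this exponent.
\end{enumerate}
\end{thm}

The cohomology of an induced module is given by Kostant's theorem \cite[III.3]{BW}. Take coefficients $F=V_\lambda\otimes\det^e$ with matching infinitesimal character. Let $b_1,\dots,b_h$ be the negatives of the coordinates of the infinitesimal characters of the $\rho_i$, decreasing within each block. Let $b_{h+1}>\dots>b_{8+r}\geq0$ be the infinitesimal character of $\sigma$. Then
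\begin{equation}\label{eq:Kostant}
\begin{gathered}
H^i\bigl(\cI(\rho_1,\dots,\rho_m;\sigma)\otimes F\bigr)=H^{i-\ell}\bigl(\fm,K_M;(\rho_1\boxtimes\dots\boxtimes\sigma)\otimes F_b\bigr),\\
\ell=\#\{i<j: b_i<b_j\}+\#\{i<j: b_i+b_j<0\},
\end{gathered}
\end{equation}
and every class is represented by a cocycle without logarithms. The constituent $F_b\subset H^\ell(\fn,F)$ has highest weight $(b_i-8-r+i)_i$. Its orthogonal factor has the form
\begin{equation}\label{eq:sign}
V_{\lambda'}\otimes{\det}^{e+\#\{i\,:\,b_i<0\}}.
\end{equation}
The twist in \eqref{eq:sign} matters only when $b_{8+r}=0$. In that case the highest weight vector contains the factors for both roots $\epsilon_i\pm\epsilon_{8+r}$ if $b_i<0$, and for neither if $b_i>0$. The reflection $\epsilon_{8+r}\mapsto-\epsilon_{8+r}$ interchanges these two factors, which gives the sign.

\section{Cohomological representations}\label{sec:VZ}

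We recall results of Vogan and Zuckerman \cite{VZ}. Let $W$ be the sum of an isotropic subspace of $\C^r$ and one of $\C^{r+16}$. Let $x\in\fk$ act by $1$ on $W$, by $-1$ on $\overline W$ and by $0$ on their orthogonal complement. It defines a parabolic subalgebra $\fq=\fl+\fu$, and its centralizer $L\subset G_r$ is the product of a unitary group and an orthogonal group $L_O$. Let $F=V_{(c^{\dim W})}$, let $f\in F$ span the top eigenspace of $x$, and put $R=\dim\fu\cap\fp$.

These data define an irreducible unitary representation of the identity component $G_r^0$. Its lowest $\fk$-type is generated by a line of the same weight as $\wedge^R(\fu\cap\fp)\otimes f$, which we call the \emph{top line}. We extend the representation to $G_r^0L$ so that $L_O\cap K$ acts trivially on the top line, and induce to $G_r$. The result $A$ is irreducible. In its lowest $K$-type $\mu$, the top line is the full eigenspace for the largest eigenvalue of $x$. On every other $K$-type of $A$ the element $x$ has a larger eigenvalue. The complex computing $H^*(A\otimes F\otimes\det^e)$ has zero differential, and restriction of cochains identifies its part of degree $i$ with
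\begin{equation}\label{eq:VZ}
\operatorname{Hom}_{L\cap K}\bigl(\wedge^R(\fu\cap\fp)\otimes\wedge^{i-R}(\fl\cap\fp)\otimes f\otimes{\det}^e,\ \text{top line}\bigr).
\end{equation}

From now on $k\in\{0,2,4,6,8\}$. We need two families of such representations.
\[
\begin{array}{c|c|c}
 & X_{r,k}\quad(r\leq2) & Y_{r,k}\quad(r=2,3)\\\hline
L & \Un(k)\times\Ort(r,r+16-2k) & \Un(1,k+1)\times\Ort(r-2,r+14-2k)\\
F & V_{((2-r)^k)} & V_{((3-r)^{k+2})}\\
\mu & 1\boxtimes V_{(2^k)} & V_{(18-k)}\boxtimes V_{(2^{k+1})}\\
R & rk & 17-k\ (r=2),\quad 19\ (r=3)
\end{array}
\]
Thus $X_{0,k}=V_{(2^k)}$ and $X_{r,0}$ is trivial. We also write $X_{3,0}$ for the trivial representation of $G_3$. The group $L_O\cap K$ acts on $\wedge^R(\fu\cap\fp)$ trivially in the first family and by $\det$ in the second. So \eqref{eq:VZ} gives one class in each of the following degrees, and no others.
\begin{equation}\label{eq:degrees}
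\begin{array}{l|l}
X_{1,k}\otimes\wedge^k & k\\
X_{1,k}\otimes\wedge^k\otimes\det & 17-k\\
X_{2,k}\otimes\det & \text{none}\\
X_{3,0} & 0,4,8,\dots,36\\
Y_{2,k}\otimes\wedge^{k+2}\otimes\det & 17-k,\,19-k,\dots,\,19+k\\
Y_{3,k} & 36-2k,\,38-2k,\dots,\,38
\end{array}
\end{equation}
For the third line, note that the invariant forms for $\SO_0(2,18-2k)$ are spanned by the powers of the Euler class of $\SO(2)$ and by the Euler class of $\SO(18-2k)$. None of them transforms by $\det$. The fourth line is the even cohomology $\C[\kappa]/(\kappa^{10})$ of the Grassmannian of $3$-planes in $\R^{22}$.

Let $\Delta_w$ be the cuspidal representation of $\mathrm{PGL}_2$ attached to the cusp form of level one and weight $w+1\in\{12,16,18,20\}$. For $k\neq6$ put
\[ \delta_k=\Delta_{19-k}\,|\det|^{(k+1)/2}. \]
Its infinitesimal character is $(10,k-9)$. We use the same symbol for its real component.

\begin{lem}\label{lem:local}
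In each of the following cases, $J$ is the unique irreducible quotient of $\rho\rtimes\sigma$, and the lowest $K$-type $\mu$ of $J$ occurs exactly once in $\rho\rtimes\sigma$.
\[
\begin{array}{c|c|c|c|l}
 & J & \rho & \sigma\\\hline
\mathrm{(a)} & X_{r,k} & |\cdot|^{7+r-k} & X_{r-1,k} & r=1,2,\ (r,k)\neq(1,8)\\
\mathrm{(b)} & Y_{3,k} & |\cdot|^{8-k} & Y_{2,k} & k\leq4\\
\mathrm{(c)} & Y_{2,k} & \delta_k & X_{0,k} & k\neq6\\
\mathrm{(d)} & Y_{3,8} & \delta_8 & X_{1,8}
\end{array}
\]
\end{lem}
\begin{proof}
Choose $\fa$ in the orthogonal factor of $\fl$ in cases (a) and (b), and in the unitary factor in cases (c) and (d). Then $x\in\fm$, and $\rho\boxtimes\sigma$ is a Vogan--Zuckerman module for $\fq\cap\fm$. By \cite[Theorem 6.16]{VZ}, the Langlands exponent of $J$ is the half sum of the positive restricted roots of $L$. That theorem and induction in stages show that $J$ is the unique irreducible quotient of the representation induced from $(\rho\boxtimes\sigma)\otimes\chi$, for some character $\chi$ of $\pi_0(M)$.

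Let $\mu_M$ be the lowest $K_M$-type of $\rho\boxtimes\sigma$. The largest eigenvalue of $x$ is the same on $\mu$ and $\mu_M$, namely $2k$ in case (a) and $20+k$ otherwise. Hence $\mu_M\otimes\chi$ is the only $K_M$-type of the inducing module that can occur in $\mu$. It can occur only once, with the top lines corresponding. Frobenius reciprocity now gives the multiplicity statement. It also shows that $\chi$ is trivial on $L\cap K_M$, because this group acts in the same way on the top lines of $\mu$ and $\mu_M$. Therefore twisting by $\chi$ does not change $\rho\boxtimes\sigma$.
\end{proof}

Dually, $J$ is the unique irreducible submodule of $\rho^\vee\rtimes\sigma$. The module $X_{1,8}$ restricts to an irreducible unitary principal series of $G_1^0$, and Frobenius reciprocity gives
\begin{equation}\label{eq:split}
1\rtimes X_{0,8}\cong X_{1,8}\oplus(X_{1,8}\otimes\det).
\end{equation}

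\section{Arthur parameters}\label{sec:Arthur}

We write Arthur parameters as formal sums $\bigoplus\pi_i[d_i]$, as in \cite{CL}. A \emph{block} is one of the following summands. The second entry is the set of positive eigenvalues of its infinitesimal character.
\[
\begin{array}{ll@{\qquad}ll@{\qquad}ll}
\Delta_{11}[2] & [5,6] & \Delta_{11}[10] & [1,10] & \Delta_{17}[2] & [8,9]\\
\Delta_{11}[4] & [4,7] & \Delta_{15}[2] & [7,8] & \Delta_{17}[4] & [7,10]\\
\Delta_{11}[6] & [3,8] & \Delta_{15}[4] & [6,9] & \Delta_{19}[2] & [9,10]\\
\Delta_{11}[8] & [2,9] & \Delta_{15}[6] & [5,10] & \Delta_{19,7}[2] & [3,4]\cup[9,10]
\end{array}
\]

\begin{thm}\label{thm:parameters}
A small square-integrable representation $\pi$ of $G_r$ has a parameter
\[ \psi=\psi'\oplus[2a+1]\oplus[1]\quad(a\geq1)\qquad\text{or}\qquad\psi=\psi', \]
where $\psi'$ is a sum of blocks. The set $S$ is the disjoint union of the intervals of the blocks and, in the first case, of $[0,a]$.
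\end{thm}
\begin{proof}
Chen and Zou \cite[Theorem 2.1]{CZ} attach a multiplicity-free parameter to $\pi$. It is the parameter of the theta lift of $\pi$ to $\Sp_{2N}$, for large $N$, with the summand $[2N-2r-15]$ removed. This lift is unramified at every prime. Indeed, the squared norm of the spherical vector is the integral of the spherical function of $\pi_p$ against $[\Lambda:\Lambda\cap g\Lambda]^{-N}$, where $\Lambda=\II_{r,r+16}\otimes\Z_p$, and this integral is close to $1$. The infinitesimal character of the lift is given by \cite{Przebinda}. So the constituents of $\psi$ have level one and $\psi$ has the infinitesimal character of $\pi$ \cite[Section 8.1]{CL}. By \cite[Theorem F]{CL}, the algebraic cuspidal representations of level one and motivic weight at most $20$ are $1$, $\Delta_{11}$, $\Delta_{15}$, $\Delta_{17}$, $\Delta_{19}$ and the representation $\Delta_{19,7}$ of $\mathrm{PGL}_4$. The claim follows since $S$ consists of distinct integers.
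\end{proof}

The root number $\varepsilon(\Delta_w)$ is $-1$ for $w=17$ and $1$ otherwise. The central values for $w=11,15,19$ are known to be non-zero. With the Euler product and the functional equation this gives
\begin{equation}\label{eq:nonzero}
L(s,\Delta_w)\neq0\quad\text{for }s\in\tfrac12+\Z,\ s>-\tfrac w2,\ (s,w)\neq(\tfrac12,17).
\end{equation}

We state the multiplicity formula for the symplectic parameters that we need.

\begin{thm}[{\cite{Arthur,AMR}; see \cite[Section 2]{Atobe}}]\label{thm:Sp}
Let $\psi'$ be a sum of blocks with disjoint intervals, of dimension $2j$. A discrete automorphic representation $\sigma$ of $\Sp_{2j}$ with parameter $\psi'\oplus[1]$ has multiplicity one and is determined by $\sigma_\infty$. This is a Vogan--Zuckerman module with Levi subgroup $\prod\Un(m_i,n_i)$, with one factor for each interval and $m_i+n_i$ the number of integers in it. For a block $\Delta_w[d]$ we have
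\[ (-1)^{n_i+d/2}=\varepsilon(\Delta_w). \]
\end{thm}

Here $n_i$ counts negative coordinates, so the holomorphic representation has all $n_i=0$. At a prime the local packet is a single unramified representation, because only the summand $[1]$ has good parity \cite[Proposition 5.1]{Xu}. The formula says that $n_i$ is even for the blocks
\begin{equation}\label{eq:even}
\Delta_{11}[4],\quad\Delta_{11}[8],\quad\Delta_{15}[4],\quad\Delta_{17}[2],
\end{equation}
and odd for all other $\Delta_w[d]$.

\begin{prp}\label{prp:definite}
The small automorphic representations of $G_0$ are the following six, each of multiplicity one.
\[
\begin{array}{c|l|c}
 & \psi & \{0,\dots,10\}\setminus S\\\hline
\tau_0 & [15]\oplus[1] & 10,9,8\\
\tau_0' & \Delta_{11}[4]\oplus[7]\oplus[1] & 10,9,8\\
\tau_2 & \Delta_{17}[2]\oplus[11]\oplus[1] & 10,7,6\\
\tau_4 & \Delta_{15}[4]\oplus[7]\oplus[1] & 10,5,4\\
\tau_6 & \Delta_{17}[2]\oplus\Delta_{11}[4]\oplus[3]\oplus[1] & 10,3,2\\
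\tau_8 & \Delta_{11}[8] & 10,1,0
\end{array}
\]
The real component of $\tau_k$ is $X_{0,k}$, and that of $\tau_0'$ is $X_{0,0}$.
\end{prp}
\begin{proof}
We apply the multiplicity formula for $\SO(16)$ \cite[Theorem 8.5.8]{CL}, \cite{Taibi}. Its condition for a block $\Delta_w[d]$ is $(-1)^{d/2}=\varepsilon(\Delta_w)^{1+\min(d,2a+1)}$, where the right side is $1$ if $\psi=\psi'$. Apart from \eqref{eq:even}, this leaves only $\Delta_{19,7}[2]$, and $\Delta_{17}[4]$ with $a=1$ or $\psi=\psi'$. As $|S|=8$, either would have to be accompanied by $\Delta_{11}[2]$ or $\Delta_{15}[2]$, which violate the condition. The disjoint sums of the blocks \eqref{eq:even} give the table, and they all satisfy the condition. The multiplicity for $\SO(16)$ is one in the first five cases and two in the last. So each parameter gives one representation of the orthogonal group.

The real component is $V_{(2^k)}$ or $V_{(2^k)}\otimes\det$, and these agree for $k=8$. Both lattices of rank $16$ contain $16$ orthogonal roots. A non-zero tensor that changes sign under all $16$ reflections has degree at least $16$. This excludes the twist by $\det$ for $k\leq6$.
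\end{proof}

Let $\pi$ be a cuspidal representation of level one of an even orthogonal or a symplectic group, with parameter $\psi=\bigoplus\pi_i[d_i]$, and let $\rho$ be $1$ or $\Delta_w$. The intertwining operator of the Eisenstein series induced from $\rho|\det|^s\boxtimes\pi$ is its real component times
\[ c(s,\rho,\psi)=\frac{\zeta(2s)}{\zeta(2s+1)}\prod_i\frac{L(s-\frac{d_i-1}2,\rho\times\pi_i)}{L(s+\frac{d_i+1}2,\rho\times\pi_i)}, \]
where the first factor is omitted for $\rho=1$ (compare \cite{MS}). If $\pi_\infty$ is tempered and $s>0$, the real operator is holomorphic and its image is the Langlands quotient. So a square-integrable form with this cuspidal support exists exactly when $c$ has a pole. In that case the space of such forms is the space of residues, and it is isomorphic to the Langlands quotient \cite{MW}.

\begin{lem}\label{lem:poles}\leavevmode
\begin{enumerate}[(i)]
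\item For $k\leq6$, the function $c(s,1,\psi(\tau_k))$ has a simple pole at $s=8-k$.
\item Let $\tau=\tau_k$ with $k\neq6$, or $\tau=\tau_0'$ and $k=0$. Then $c(s,\Delta_{19-k},\psi)$ has a simple pole at $s=\frac{k+1}2$, both for $\psi=\psi(\tau)$ and for $\psi=\psi'(\tau)\oplus[1]$.
\item For $\tau=\tau_0,\tau_0'$, the function $c(s,\Delta_{17},\psi(\tau))$ is holomorphic at $s=\frac12$.
\end{enumerate}
\end{lem}
\begin{proof}
The denominators are convergent Euler products. In (i) the pole comes from $\zeta(s-7+k)$. In (ii) it comes from $\zeta(2s)$ if $k=0$, and from $L(s-\frac{k-1}2,\Delta_{19-k}\times\Delta_{19-k})$ otherwise. The remaining factors are values of $\zeta$ at integers $\geq2$, values covered by \eqref{eq:nonzero} and, for $\tau_0'$, the value $L(-1,\Delta_{19}\times\Delta_{11})$. The last is non-zero by the functional equation, as the gamma factor is $\Gamma_\C(s+15)\Gamma_\C(s+4)$. In (iii) the zero of $L(s,\Delta_{17})$ cancels the pole of $\zeta(2s)$.
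\end{proof}

\section{Theta correspondence and cusp forms}\label{sec:Theta}

We normalize theta lifts so that lifts from $G_0$ are holomorphic. Let $\pi$ be a cuspidal representation of an orthogonal group in $2n$ variables. We use two general facts.
\begin{itemize}
\item If the partial standard $L$-function of $\pi$ has a pole at $n-j>0$, then there is a set $T$ of places, of even cardinality, such that $\pi\otimes\prod_{v\in T}\det_v$ has a non-zero lift to $\Sp_{2j}$ \cite[Theorem 1.1]{GJS}.
\item The first non-zero lift of $\pi$ is cuspidal and irreducible, and it determines both $\pi$ and the member of the Witt tower on which $\pi$ lives \cite{Moeglin,Rallis84}.
\end{itemize}
The next lemma finds the pole from the summand $[2a+1]$. This argument is used in \cite{BMM} for indefinite groups, and in \cite{CL} and \cite[Section 5]{Mueller} for definite lattices.

\begin{lem}\label{lem:lift}
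Let $\pi$ be a small cuspidal representation of $G_r$ with $\psi'\neq0$, and let $2j=\dim\psi'$. Suppose that $\psi\neq\psi'$ or $\pi=\tau_8$. Then the first non-zero lift of $\pi$ is a representation $\sigma(\pi)$ of $\Sp_{2j}$ with parameter $\psi'\oplus[1]$.
\end{lem}
\begin{proof}
First let $\psi\neq\psi'$ and put $n=8+r$, so that $a+1=n-j$. The factor $\zeta(s-a)$ of $L(s,\pi)$ has a pole at $s=a+1$. By \eqref{eq:nonzero}, another factor can vanish there only if $a=1$ and $\psi'$ contains $\Delta_{17}[4]$. This would force $|S|\leq8$, and Proposition \ref{prp:definite} excludes it. Hence a twist of $\pi$ by some $T$ lifts to $\Sp_{2j}$.

Suppose that $T$ contains a prime $p$, and let $\Lambda=\II_{r,r+16}\otimes\Z_p$. Then the character $\det$ of $\Ort(\Lambda)$ occurs in the functions on $(\Lambda\otimes\Q_p)^j$. But the orthogonal complement in $\Lambda$ of $j<n$ vectors is primitive of rank greater than $n$, so its reduction modulo $p$ is not totally singular. Thus every $j$-tuple is fixed by a reflection of $\Lambda$, a contradiction. So $T\subset\{\infty\}$, and $T$ is empty.

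If $\pi$ lifted to $\Sp_{2j-2}$, then $p^{a+1}$ would be a Satake eigenvalue of $\pi_p$ for almost all $p$ \cite{Rallis82}. This is impossible: by the Ramanujan conjecture, known for the constituents of $\psi'$ \cite[Section 8.2]{CL}, the eigenvalues coming from $\psi'$ have absolute values in $p^{1/2+\Z}$. The parameter of the lift is given by \cite{Rallis82}.

For $\tau_8$, consider the theta series of degree $8$ of $E_8\oplus E_8$ with the pluriharmonic coefficient $\det(x'+ix'')^2$. Here $x',x''$ are the $8\times8$ matrices of the two components in orthonormal coordinates. This series is a lift from $\tau_8$. Every embedding of $E_8$ lands in one summand and contributes $1$, so the series is non-zero. There is no earlier lift, because $V_{(2^8)}$ does not occur in polynomials on $7$ vectors.
\end{proof}

\begin{lem}\label{lem:signature}
The numbers $n_i$ attached to $\sigma(\pi)$ by Theorem \ref{thm:Sp} satisfy $2\sum n_i\leq r$.
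\end{lem}
\begin{proof}
The module $\sigma_\infty$ is a quotient of the Fock space. As a representation of $\Un(j)$, this space is
\[ {\det}^8\otimes\operatorname{Sym}(\C^j\otimes\C^{r+16})\otimes\operatorname{Sym}((\C^j)^*\otimes\C^r). \]
So each $\Un(j)$-type $\nu$ of $\sigma_\infty$ has at most $r$ entries less than $8$. Its degree is $\sum|\nu_l-8|$. A type of minimal degree in $\sigma_\infty$ occurs in the joint harmonics \cite{Howe}, and then it has at most $r/2$ entries less than $7$ \cite{KV}.

Order the intervals from the top, let $t_i$ be the largest element of the $i$-th, and put $M_i=\sum_{l<i}m_l$ and $N_i=\sum_{l<i}n_l$. Then $t_i+1+M_i+N_i\geq|S|=8+r$. By \cite{VZ}, the lowest type $\mu$ of $\sigma_\infty$ has
\begin{align*}
&m_i\text{ entries equal to}\quad t_i+1+M_i-N_i-n_i\ \geq\ 8+r-2N_i-n_i,\\
&n_i\text{ entries equal to}\quad M_i+m_i-N_i-t_i-1.
\end{align*}
The entries of the second kind are at most $6$, because $M_i\leq8$, and $m_i<t_i$ when $n_i>0$. Suppose an entry of the first kind is less than $8$. Then $2N_i+n_i>r$. Counting the entries less than $8$ gives $N_i+m_i+n_i\leq r\leq3$. So $m_i+n_i=2$, $n_i\leq1$ and $N_i\leq r-2$. Hence $2N_i+n_i\leq2r-3\leq r$, a contradiction.

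Let $\eta_l=1$ on the entries of the first kind and $\eta_l=-1$ on the others. Every type $\nu$ of $\sigma_\infty$ is $\mu$ plus a sum of roots of $\fu\cap\fp$, and $\eta$ is non-negative on these roots. Therefore
\[ \sum|\nu_l-8|\geq\sum\eta_l(\nu_l-8)\geq\sum\eta_l(\mu_l-8)=\sum|\mu_l-8|. \]
So $\mu$ has minimal degree. It has $\sum n_i$ entries less than $7$, which proves the lemma.
\end{proof}

\begin{prp}\label{prp:nocusp}
For $r=1,2,3$ there are no non-zero small cusp forms on $G_r$.
\end{prp}
\begin{proof}
Let $\pi$ be small and cuspidal. If $\psi=\psi'$, then $r=2$ and $\psi=\Delta_{11}[10]$. Up to the outer automorphism, the real packet for $\SO(2,18)$ has one member, with Levi subgroup $\Un(1,9)$. By \cite[Theorem 4.0.1]{Taibi}, the square-integrable forms with this parameter form a module of length two over $\SO(2,18)$. The residues with support $(\delta_8;\tau_8)$ given by Lemma \ref{lem:poles}(ii) exhaust this module, since their infinitesimal character is not fixed by the outer automorphism. This is a contradiction. If $\psi'=0$, then $\pi$ consists of constants and is not cuspidal.

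So Lemmas \ref{lem:lift} and \ref{lem:signature} apply. Note that $S$ omits $3-r$ elements of $\{0,\dots,10\}$. A block $\Delta_{19,7}[2]$ would have to be accompanied by $\Delta_{11}[2]$ or $\Delta_{15}[2]$ if $r=1$, and by both if $r\geq2$. These have odd $n_i$, contrary to Lemma \ref{lem:signature}.

Suppose that all $n_i$ vanish. Then all blocks belong to \eqref{eq:even}, so $\psi'=\psi'(\tau)$ for one of the $\tau$ in Proposition \ref{prp:definite}. Theorem \ref{thm:Sp} gives $\sigma(\pi)=\sigma(\tau)$. This is impossible, since $\pi$ and $\tau$ live on different members of one Witt tower.

Otherwise $\sum n_i=1$ and $r\geq2$. Exactly one block lies outside \eqref{eq:even}, and $S$ omits at most one element. The list of intervals leaves
\[ \psi'=\Delta_{19}[2],\quad\Delta_{19}[2]\oplus\Delta_{11}[4],\quad\Delta_{17}[4],\quad\Delta_{15}[6]. \]
Take $\tau=\tau_0,\tau_0',\tau_2,\tau_4$ and $k=0,0,2,4$ respectively, with $\sigma(\tau_0)$ the trivial representation of $\Sp_0$. By Lemma \ref{lem:poles}(ii), $\Sp_{2j}$ has a residual representation with cuspidal support $(\delta_k;\sigma(\tau))$. Its parameter is $\psi'\oplus[1]$. Its real component is the Langlands quotient of $\delta_k\rtimes\sigma(\tau)_\infty$. By \cite[Theorem 6.16]{VZ}, this is the module with $n_i=1$ for the block $\Delta_{19-k}[k+2]$ and $n_i=0$ otherwise. By multiplicity one the residual representation equals the cuspidal representation $\sigma(\pi)$, which is absurd.
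\end{proof}

\section{Residues of Eisenstein series}\label{sec:Residues}

By Proposition \ref{prp:nocusp}, every small cuspidal support contains one of the six representations $\tau$. Its other constituents are characters and twists of the $\Delta_w$. Indeed, a cuspidal representation of $\GL_2$ or $\GL_3$ with regular integral infinitesimal character is a twist of an algebraic one, so \cite[Theorem F]{CL} applies. A twist of $\Delta_w$ uses two numbers with sum $w$ from the last column in Proposition \ref{prp:definite}. So $G_3$ has thirteen small supports:
\begin{equation}\label{eq:supports}
\begin{array}{lll}
\mathrm{(A)} & (10,9-k,8-k;\tau_k), & (10,9,8;\tau_0'),\\
\mathrm{(B)} & (10,\Delta_{17}|\det|^{1/2};\tau_0), & (10,\Delta_{17}|\det|^{1/2};\tau_0'),\\
\mathrm{(C)} & (8-k,\delta_k;\tau_k)\quad(k\neq6), & (8,\delta_0;\tau_0').
\end{array}
\end{equation}
Those of $G_1$ and $G_2$ arise by deleting entries.

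\begin{prp}\label{prp:tempered}
Let $r\geq1$ and let $\varphi$ be a small support. Then $\cA^t_\varphi=0$ outside the following cases.
\begin{enumerate}[(i)]
\item $\varphi=(7+r-k,\dots,8-k;\tau_k)$ with $(r,k)\neq(1,8)$, and $k=0$ if $r=3$. Then $\cA^t_\varphi$ is zero or isomorphic to $X_{r,k}$. It is non-zero if $r=1$ or $k=0$.
\item $\varphi=(\delta_k;\tau)$ with $\tau$ and $k$ as in Lemma \ref{lem:poles}(ii). Then $\cA^t_\varphi\cong Y_{2,k}$.
\item $\varphi=(8-k,\delta_k;\tau_k)$ with $k\leq4$. Then $\cA^t_\varphi\cong Y_{3,k}$. It consists of the residues at a simple pole of the Eisenstein series induced from $\cA^t_{(\delta_k;\tau_k)}$.
\item $\varphi=(0;\tau_8)$ or $\varphi=(0,\delta_8;\tau_8)$. Call these spaces $\cE_1$ and $\cE_3$. The constant term embeds $\cE_1$ as a direct summand in $\cI(0;\tau_8)$. The space $H^*(\cE_1\otimes\wedge^8)$ is a line in degree $8$, and
\[ H^*(\cE_1\otimes\wedge^8\otimes\det)=0,\qquad H^*(\cE_3)=0. \]
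\end{enumerate}
\end{prp}
\begin{proof}
By Theorem \ref{thm:parameters}, the characters in the support of a square-integrable form must extend the interval $[0,a]$ of $\tau$, which is empty for $\tau_8$. This leaves the supports (i)--(iii) and the two in Lemma \ref{lem:poles}(iii). Lemmas \ref{lem:poles} and \ref{lem:local} exclude the last two, and prove (ii) and the case $r=1$ of (i). An Eisenstein series at a unitary point is small only if it is induced from $|\cdot|^0$ and a square-integrable representation $\sigma$ with $0\notin S$. Then $\sigma$ is $X_{0,8}$ or $Y_{2,8}$. By Theorem \ref{thm:Franke}(ii), the list of supports is complete.

\emph{The space $\cE_1$.} For either $\sigma$ put $\cI=\cI(0;\sigma)$, and let $\cE$ be the corresponding space. The intertwining operator is an involution of $\cI$. By the functional equation, the constant term identifies $\cE$ with its fixed space. On the special orthogonal group, $\sigma$ splits into two modules exchanged by the outer automorphism, and accordingly $\cI=\cI^+\oplus\cI^-$. The involution exchanges these summands, and so do the elements of $K$ of determinant $-1$. The operator that is $\pm1$ on $\cI^\pm$ therefore gives
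\[ \cI\cong\cE\oplus(\cE\otimes\det). \]
Let $\cE^0\subset\cE$ be the part without logarithms. It is unitary. Since the infinitesimal character is regular, $\cE^0$ is the subspace on which the centre of $U(\fg)$ acts by scalars, so it meets every non-zero submodule. By the remark after \eqref{eq:Kostant}, the cohomology of $\cE^0$ surjects onto that of $\cE$.

By \eqref{eq:split}, $\cE_1^0$ is $X_{1,8}$ or $X_{1,8}\otimes\det$. Lift $\sigma(\tau_8)$ from $\Sp_{16}$ to $G_1$, in level one. The constant term of this lift is the lift to $G_0$ \cite{Rallis84}, so we obtain a non-zero submodule of $\cE_1$. Its $\Ort(17)$-types occur in polynomials on $8$ vectors. The type $V_{(2^8)}\otimes\det$ has a Young diagram with $9$ rows and does not occur there. Hence $\cE_1^0\cong X_{1,8}$. Now $H^*(\cI\otimes\wedge^8)$ is a line in degree $8$ by \eqref{eq:Kostant}, while $X_{1,8}\otimes\wedge^8\otimes\det$ has cohomology only in degree $9$. This proves the claims about $\cE_1$.

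\emph{The rest of (i).} For $k=0$ the forms are the constants. Let $r=2$ and $a=9-k$. The component at $p$ of a square-integrable representation is a constituent of the representation induced from the trivial representation of $\SO_{2a+2}$ and unitary characters of groups $\GL_d$ with $d$ even. By the geometric lemma, in each exponent of its Jacquet module the entries with integral real part are $-a,1-a,\dots,0$, in this order. So the only cuspidal exponent is $(-a,1-a)$, and by regularity there are no logarithms. The constant term thus embeds the semisimple module $\cA^t_\varphi$ in $|\cdot|^{-a}\rtimes X_{1,k}$. Now apply Lemma \ref{lem:local}(a).

\emph{The supports $(8-k,\delta_k;\tau_k)$.} Consider a form on $\GL_3$ whose support consists of $|\cdot|^{\pm(8-k)}$ and one of $\delta_k,\delta_k^\vee$. The induced representation of $\GL_3(\R)$ is irreducible, because $\pm(8-k)$ lies strictly between the two coordinates of the discrete series \cite{SV}. The finite part of the intertwining operator at the dominant point is $L(u,\Delta_{19-k})/L(u+1,\Delta_{19-k})$ with $u\geq\frac32$. So this operator is holomorphic and invertible. By Theorem \ref{thm:Franke}(i), a non-zero form has non-zero constant terms along both maximal parabolic subgroups of $\GL_3$.

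Hence every cuspidal exponent of a form in $\cA_\varphi$ occurs in both orders. For a tempered form the first entry is not positive, so only $|\cdot|^{k-8}$ and $\delta_k^\vee$ occur. Taking constant terms gives embeddings
\[ \cA^t_\varphi\hookrightarrow|\cdot|^{k-8}\rtimes Y_{2,k}\quad(k\leq4),\qquad\cE_3^0\hookrightarrow\delta_8^\vee\rtimes X_{1,8}. \]
By Lemma \ref{lem:local}(d) we get $\cE_3^0\cong Y_{3,8}$, which has cohomology only in even degrees. By \eqref{eq:Kostant} with $\ell=10$ and \eqref{eq:degrees}, $\cI(0;Y_{2,8})$ has cohomology only in odd degrees. So $H^*(\cE_3)=0$.

Finally let $k\leq4$. The point $(s_1,s_2)=(8-k,\frac{k+1}2)$ is strictly dominant. By Lemma \ref{lem:poles}, the cuspidal Eisenstein series has simple poles along $s_1=8-k$ and $s_2=\frac{k+1}2$. The factors for the roots $s_1\pm s_2$ are holomorphic and non-zero there. The double residue is non-zero, as its constant term for the longest Weyl element shows. It is square-integrable, because both entries of each of its exponents are negative. Taking the residue in $s_2$ first and using Lemma \ref{lem:local}(b), we obtain (iii).
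\end{proof}

The next lemma gives most of the differentials. For related results on residual classes, see Rohlfs and Speh \cite{RS} and Mundy \cite{Mundy}.

\begin{lem}\label{lem:boundary}
Let $k\leq4$ and let $J$ be a space of residues from Proposition \ref{prp:tempered}(iii) or (ii). Take $\rho,\sigma$ from Lemma \ref{lem:local}(b) or (c), and $F=\C$ or $F=\wedge^{k+2}\otimes\det$, respectively. Let $\cB$ be the span of the Laurent coefficients of the Eisenstein series at the pole, so that
\[ 0\to J\to\cB\to\cI(\rho;\sigma)\to0 \]
is exact. Then the connecting map $H^i(\cI(\rho;\sigma)\otimes F)\to H^{i+1}(J\otimes F)$ is injective.
\end{lem}
\begin{proof}
Identify $\fp=\fg/\fk$ with $\fa+\fp_M+\fn$, and $F$ with its dual. Cochains for $\rho\rtimes\sigma$ then become $K_M$-maps from $\wedge^*(\fa+\fp_M+\fn)\otimes F$ to $\rho\boxtimes\sigma$. By \eqref{eq:Kostant}, a non-zero class is represented by a cocycle $\phi\neq0$ that factors through the summand $\wedge^*\fp_M\otimes F_b^*$. Let $s_0$ be the pole and let $\phi_s$ be the flat extension of $\phi$. Then $d\phi_s=(s-s_0)\,\alpha\wedge\phi_s$ for a generator $\alpha$ of $\fa^*$. So the connecting map sends $\phi$ to the residue of the Eisenstein series of $\alpha\wedge\phi$. This is the image of $\alpha\wedge\phi$ under $\rho\rtimes\sigma\to J$. The complex of $J\otimes F$ has zero differential, so it suffices to show that this cochain is non-zero.

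Let $\fq=\fl+\fu$ and $f$ belong to $J$. Let $\fl_1$ be the factor of $\fl$ containing $\fa$, that is, $\mathfrak{so}(1,17-2k)$ in case (b) and $\fu(1,k+1)$ in case (c). As $\fu$ is stable under $\fa$ and under the Cartan involution, our identification sends
\[ \fu\cap\fp\ \text{ to }\ (\fu\cap\fp_M)+(\fu\cap\fn),\qquad\fl_1\cap\fp\ \text{ to }\ \fa+(\fl\cap\fn). \]
For an $L\cap K$-invariant $y\in\wedge^*(\fl\cap\fp_M)$, it therefore sends
\[ v=\wtop(\fu\cap\fp)\wedge\wtop(\fl_1\cap\fp)\wedge y\otimes f \]
to a non-zero multiple of $\fa\wedge\wtop(\fu\cap\fp_M)\wedge y\wedge\wtop(\fq\cap\fn)\otimes f$. Here $\wtop(\fq\cap\fn)\otimes f$ is Kostant's extreme vector of $F_b^*$ for a Borel subalgebra of $\fq$ containing $\fa+(\fl\cap\fn)$. By \eqref{eq:VZ} for $M$, we can choose $y$ with $(\alpha\wedge\phi)(v)\neq0$.

The vector $v$ is killed by $\fu\cap\fk$, and $\fl\cap\fk$ acts on it as on the top line of $J$. The group $L_O\cap K$ acts by $\det$ on $\wtop(\fu\cap\fp)$. It also acts by $\det$ on $\wtop(\fl_1\cap\fp)$ in case (b), and on $f$ in case (c). So it fixes $v$, and $v$ generates the lowest $K$-type $\mu$ of $J$. Thus $\alpha\wedge\phi$ takes a non-zero value in the $\mu$-isotypic part of $\rho\rtimes\sigma$. By Lemma \ref{lem:local} this part maps injectively to $J$.
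\end{proof}

\section{Proof of the main theorem}\label{sec:Proof}

We begin with some observations on the pieces in Theorem \ref{thm:Franke}(iii), for $G_3$ and trivial coefficients.
\begin{enumerate}[1)]
\item The tempered forms on $\GL_h$, $h\leq3$, that occur are the constants and the $\Delta_w$. Indeed, an Eisenstein series at a unitary point would have a singular or non-integral infinitesimal character.
\item In \eqref{eq:Kostant}, a factor $\GL_1$ with even weight contributes one class in degree $0$. A factor $\Delta_w$ contributes one class in degree $1$. The constants on $\GL_2$, with coefficients an odd power of $\det$, contribute one class in degree $2$.
\item If the Levi factor contains $G_0$, if $\tau\neq\tau_8$ and if $b_1,b_2,b_3<0$, then the piece has no cohomology. This follows from \eqref{eq:sign} and Proposition \ref{prp:definite}.\label{obs:three}
\end{enumerate}

\begin{prp}\label{prp:contributions}
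The following supports have non-zero $H^*(\cA_\varphi)$, with one class in each degree shown. The other supports in \eqref{eq:supports} have no cohomology.
\[
\begin{array}{l|l}
(10,9,8;\tau_0) & 0,4,\dots,36\quad\text{(from the constants)}\\
(10,9-k,8-k;\tau_k),\ k=2,4,6 & 38\\
(10,\Delta_{17}|\det|^{1/2};\tau),\ \tau=\tau_0,\tau_0' & 38\\
(8,\delta_0;\tau_0') & 35
\end{array}
\]
\end{prp}
\begin{proof}
The pieces for $(10,9,8;\tau_0')$ have no cohomology by Observation \ref{obs:three}. The pieces for $(0,\delta_8;\tau_8)$ are $\cE_3$ and $\cI(\delta_8;\cE_1)$. They have no cohomology by \eqref{eq:sign} and Proposition \ref{prp:tempered}(iv).

For the other supports, Proposition \ref{prp:tempered} shows that every piece not covered by Observation \ref{obs:three} appears in the following table. The degrees come from \eqref{eq:Kostant}, \eqref{eq:sign} and \eqref{eq:degrees}, and each occurs once. For $k=8$, the module $X_{1,k}$ in row A3 is to be replaced by $\cE_1$. Powers of $|\det|$ are characters of $\GL_2$.
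\[
\begin{array}{c|l|l|c|l}
 & \text{piece} & b_1,\dots,b_h & \ell & \text{degrees}\\\hline
\mathrm{A1} & X_{3,0} & & 0 & 0,4,\dots,36\\
\mathrm{A2} & \cI(10;X_{2,k}) & -10 & 20 & \text{none}\\
\mathrm{A3} & \cI(10,9-k;X_{1,k}) & -10,\,k-9 & 38-k & 38\\
\mathrm{A4} & \cI(|\det|^{19/2};X_{1,0}) & -9,-10 & 37 & 39\\
\mathrm{A5} & \cI(10,|\det|^{1/2};\tau_8) & -10,0,-1 & 37 & 39\\\hline
\mathrm{B} & \cI(10,\Delta_{17}|\det|^{1/2};\tau) & -10,8,-9 & 37 & 38\\\hline
\mathrm{C1} & Y_{3,k} & & 0 & 36-2k,\dots,38\\
\mathrm{C2} & \cI(\delta_k;X_{1,k}) & 9-k,-10 & 19+k & 37\\
\mathrm{C3} & \cI(8-k;Y_{2,k}) & k-8 & 18-k & 35-2k,\dots,37\\
\mathrm{C4} & \cI(8-k,\delta_k;\tau) & k-8,\,9-k,-10 & 35 & 36
\end{array}
\]
In rows C1 and C3 the degrees increase in steps of $2$. Rows A1 and A4 belong only to $\tau_0$, and row A5 only to $\tau_8$. For $\tau_0'$ the rows C1 and C2 are absent. This settles the supports (B), and the supports (A) with $k=2,4,6$.

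\emph{The supports (A) with $k=0,8$.} We claim that the class of A3 does not lift to the corresponding step of the filtration. For $k=0$, a lift would have a constant term of exponent $(10,9)$ along $\GL_1^2\times G_1$ with non-zero cohomology class, given by $1\in H^0(\Gamma_1,\C)$. But this constant term factors through the one along $\GL_2\times G_1$. By \eqref{eq:Kostant}, the cohomology of the intermediate module has the tensor factor $H^*(\GL_2(\Z),\det^{-19})=0$.

For $k=8$ we use the constant term of exponent $(10,1,0)$ along $\GL_1^3\times G_0$. It detects the class because $\cE_1$ is a direct summand of $\cI(0;\tau_8)$. It factors through $\GL_1\times\GL_2\times G_0$, and $H^*(\GL_2(\Z),\det^{-9})=0$. This proves the claim.

So the class of degree $38$ cancels the class of degree $39$ from A4 or A5. What remains is the cohomology of the constants for $k=0$, and nothing for $k=8$.

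\emph{The supports (C) with $k\leq4$.} The top piece is C4, and the projection to it factors through $\cI(8-k;\cA_{(\delta_k;\tau)})$. Now $\cA_{(\delta_k;\tau)}$ is the module $\cB$ in case (c) of Lemma \ref{lem:boundary}. By that lemma, the map $\cB\to\cI(\delta_k;\tau)$ is zero on cohomology with coefficients $\wedge^{k+2}\otimes\det$. Hence the class of C4 does not lift to $\cA_\varphi$, and it cancels a class of degree $37$. For $\tau_0'$ only the class of degree $35$ in C3 remains.

For $\tau_k$, case (b) of Lemma \ref{lem:boundary} gives a submodule of $\cA_\varphi$ which is an extension of C3 by C1. Its connecting map is an injection between spaces of dimension $k+2$, so this submodule has no cohomology. The quotient is an extension of C4 by C2, and we have just seen that their two classes cancel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only small supports contribute to $H^*(\Gamma,\C)$. So Theorem \ref{thm:Franke}(i) and Proposition \ref{prp:contributions} give the Poincar\'e polynomial of $\Gamma$. By Chern--Weil theory, the classes of the constants are the powers of $\kappa$.

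It remains to compare $\cM$ with $\Gamma\backslash\cD$, whose rational cohomology is that of $\Gamma$. Let $\iota$ be the inclusion. It suffices to show that $R\iota_*\Q=\Q$. Let $z\in\cD$. The lattice vectors of square $-2$ in $z^\perp$ form a finite root system $\Phi$, whose Weyl group $W$ lies in the stabilizer $\Gamma_z$. The stalk of $R\iota_*\Q$ at $z$ is $H^*(U,\Q)^{\Gamma_z}$, where
\[ U=(\R^3\otimes z^\perp)\setminus\bigcup_{\alpha\in\Phi}\R^3\otimes(z^\perp\cap\alpha^\perp). \]
The following computation is well known (compare \cite{Moseley}). The removed subspaces and their intersections have codimensions divisible by $3$. Removing them one at a time and using the Gysin sequence, we see by induction that $U$ has cohomology only in even degrees. The fixed set of a circle of rotations of $\R^3$ is the union of the open Weyl chambers, so $\chi(U)=|W|$. Since $W$ acts freely on $U$, the quotient has Euler characteristic $1$ and no odd cohomology. Hence $H^*(U,\Q)^W=\Q$, and the same holds for the invariants of $\Gamma_z$.
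\end{proof}

\end{document}
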